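# $\ell_\infty$ and $\ell_p$ regression in the time of dense least squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm for $(1+\varepsilon)$-approximate $\ell_\infty$ regression on an $n\times d$ matrix that runs in time $\widetilde O(nd/\varepsilon+d^\omega)$, and faster on sparse matrices. The bound holds for every value of $\omega$. With $\omega\le 9/4$ and constant $\varepsilon$, it is almost linear on dense inputs once $n\ge d^{5/4}$, where earlier algorithms needed $n\ge d^{3/2}$. The same tools solve $\ell_p$ regression to high accuracy in time $\widetilde O(nd+d^\omega)$ for every fixed $p>2$.

## 1. Introduction

Given $C\in\mathbb R^{n\times d}$ with $n\ge d$, $b\in\mathbb R^n$ and $\varepsilon\in(0,1)$, we seek $x$ with
$$\|Cx-b\|_\infty\le(1+\varepsilon)\min_{x'}\|Cx'-b\|_\infty. \tag{1}$$

Write $N=\operatorname{nnz}(C)+d^2\le 2nd$. As in [AJK], we use the real RAM model. Elementary functions and random numbers have unit cost. The notation $\widetilde O$ hides factors $\operatorname{polylog}(n/\varepsilon)$, and $d^\omega$ abbreviates $d^{\omega+o(1)}$. "With high probability" (w.h.p.) means with failure probability at most $(\varepsilon/n)^c$, for any chosen constant $c$.

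### Previous results

Adil, Jiang and Kyng [AJK] solve (1) in time $\widetilde O(n^{2+1/22.5})\operatorname{poly}(1/\varepsilon)$ if $\omega=2$. Their bound for general $\omega$ is at least $n^\omega$. They leave open whether $n^{2+o(1)}+n^\omega$ is attainable.

It is now known that $\omega\le 9/4$ [O1] and that the dual exponent satisfies $\alpha_*\ge1/2$ [Uz]. A matching lower bound on $\omega$ has been announced [O2], so an improvement should not rely on $\omega=2$. The best bounds we know are the following, up to logarithmic factors.

| Method | Time |
|---|---|
| Interior point [CLS, JSWZ] | $n^\omega+n^{2.5-\alpha_*/2}+n^{2+1/18}$, now $n^{9/4+o(1)}$ |
| Interior point, tall [BLL+] | $nd+d^{2.5}$ |
| Interior point, sparse [LS] | $\sqrt d\,N$ |
| Acceleration with Lewis weights [JLS] | $d^{1/3}\varepsilon^{-2/3}$ weighted least-squares solves |
| Explicit preconditioning, then a matrix-game solver [CHW, CJST, CJJS] | at least one $n\times d$ by $d\times d$ product |

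The last row is a direct combination of known tools. For $n=d^k$, the product costs $d^{1+k+1/(4k)+o(1)}$ [Uz], and the solver of [CJST] adds $\widetilde O(nd/\varepsilon)$. This combination already gives $\widetilde O(n^\omega+n^2/\varepsilon)$ and so answers the question of [AJK]. We treat it as part of the state of the art to be beaten.

### New results

**Theorem 1.** Problem (1) can be solved w.h.p. in time
$$\widetilde O\Big(d^\omega+N^{2/3}(nd)^{1/3}\varepsilon^{-2/3}+d\sqrt N\,\varepsilon^{-1}\Big)\ \le\ \widetilde O\big(d^\omega+nd/\varepsilon\big).$$

For dense inputs with $n=d^k$, constant $\varepsilon$ and $\omega=9/4$, the exponent of $d$ becomes $\max\{1+k,\,9/4\}$. This is a polynomial improvement for every $1<k<3/2$.

| $k$ | $1.1$ | $1.25$ | $1.4$ |
|---|---|---|---|
| [AJK], at least | $2.475$ | $2.812$ | $3.15$ |
| Best previous | $2.327$ | $2.45$ | $2.5$ |
| Theorem 1 | $\mathbf{2.25}$ | $\mathbf{2.25}$ | $\mathbf{2.4}$ |

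The term $nd$ is the size of a dense input. The term $d^\omega$ is the best known cost of solving a dense linear system, which is a special case of (1).

For sparse inputs, charge [JLS] only $N$ per solve. At constant $\varepsilon$, Theorem 1 still improves on the resulting $d^{1/3}N$ by a factor $(N/n)^{1/3}$, apart from the additive $d^\omega$.

**Theorem 2.** For every fixed $p\in(2,\infty)$, one can find w.h.p. an $x$ with $\|Cx-b\|_p\le(1+\varepsilon)\min_{x'}\|Cx'-b\|_p$ in time $(nd+d^\omega)\operatorname{polylog}(n/\varepsilon)$.

Earlier high-accuracy algorithms use $\widetilde O(d^{(p-2)/(3p-2)})$ least-squares solves [JLS], time at least $n^\omega$ [AKPS, LSZ], or time $\widetilde O(nd+d^6\sqrt n)$ [LPT+].

We claim no improvement for deterministic algorithms or for high-accuracy $\ell_\infty$ regression.

### Approach

After preconditioning, stochastic gradient descent needs about $d/\varepsilon^2$ steps. We cannot afford to form the preconditioned matrix, nor to spend $d^2$ per step applying the preconditioner. Three ingredients avoid these costs.

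- Lemma 3 approximates the effect of a step on all residuals, at a cost proportional to the *squared length* of the step.
- Lemma 4 modifies gradient descent so that its squared displacements, summed over *all* dyadic time intervals, total only $\widetilde O(d)$.
- Lemma 5 reduces the variance of softmax gradients without computing the normalizing constant. This allows acceleration.

Several ideas come from earlier work. Lewis-weight preconditioning was combined with stochastic gradients in [DLS]. Rejection sampling from a softmax, with proposals maintained by sketches at several scales, follows [ACJ+, CJJS]. Our momentum is of Katyusha type [All], with an optimistic hint [RS].

## 2. Preconditioning

We use three standard facts.

**(T1)** [NN, CLM+] For $A\in\mathbb R^{n\times d}$, in time $\widetilde O(\operatorname{nnz}(A)+d^\omega)$ one can compute w.h.p. a matrix $H$ with $A^\top A\preceq H\preceq2A^\top A$, and numbers $\tilde\sigma_i\in[\sigma_i,2\sigma_i]$. Here $\sigma_i=a_i^\top(A^\top A)^+a_i$ are the leverage scores, whose sum is at most $d$.

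**(T2)** (CountSketch [CCF]) For $m\le n$ there is a random matrix $S_m$ with $\widetilde O(m)$ rows and $\widetilde O(1)$ nonzeros per column, with the following property. For each fixed $u\in\mathbb R^n$, from $S_mu$ one computes in time $\widetilde O(n)$ a vector $\hat u$ such that $\|\hat u-u\|_\infty\le\|u\|_2/\sqrt m$ w.h.p.

**(T3)** [Ver] Take $D=\widetilde O(d)$ independent samples from $\mathcal N(0,\Sigma)$ in $\mathbb R^d$, with $D$ large enough. W.h.p. their second-moment matrix lies between $\frac23\Sigma$ and $\frac43\Sigma$. Moreover, w.h.p. every set in a given class of VC dimension $O(d)$ has empirical measure within $1/10$ of its probability.

We discard zero rows of $C$. We may also assume full column rank: the matrix $H$ from (T1) has the same kernel as $C$, so it identifies a column basis in time $\widetilde O(d^\omega)$.

Applying (T1) to $[C\ b]$ and minimizing the resulting quadratic form gives a point $x_{\rm ls}$ whose $\ell_2$ residual is at most $\sqrt2$ times the optimum. Hence
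$$\|Cx_{\rm ls}-b\|_p\le\sqrt{2n}\,\min_x\|Cx-b\|_p\qquad(2\le p\le\infty). \tag{2}$$

The first lemma uses the averaging argument of [CCLY, JLS]. Let $c_i$ denote the rows of $C$.

**Lemma 1.** Fix exponents $p_1,\dots,p_n\in[2,\infty]$. In time $\widetilde O(\operatorname{nnz}(C)+d^\omega)$ one can compute w.h.p. weights $\pi_i\ge1/(3n)$ with $\sum_i\pi_i\le1$ such that the following holds. If $A$ has rows $a_i=\pi_i^{-1/p_i}c_i$ and $\Pi=\operatorname{diag}(\pi)$, then
$$a_i^\top(A^\top\Pi A)^{-1}a_i\le6d\quad\text{for all }i.$$

*Proof.* Denote the left side by $\rho_i(\pi)$. Then
$$\ln\rho_i(\pi)=-\frac2{p_i}\ln\pi_i-\ln\min_{c_i^\top x=1}\sum_j\pi_j^{1-2/p_j}(c_j^\top x)^2.$$
The minimum is a positive, concave, nondecreasing function of $\pi>0$. So $\ln\rho_i$ is convex and nonincreasing.

The number $\pi_i\rho_i(\pi)$ is the $i$th leverage score of the matrix with rows $\pi_j^{1/2-1/p_j}c_j$. Let $\tilde\sigma_i(\pi)$ be its estimate from (T1). Set $\pi^0_i=1/(3n)$ and $\pi^{k+1}_i=\tilde\sigma_i(\pi^k)/(3d)$. Every $\pi^k$ has sum at most $2/3$, and $\rho_i(\pi^k)\le3d\,\pi_i^{k+1}/\pi_i^k$.

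Let $\bar\pi$ be the average of $\pi^0,\dots,\pi^{L-1}$, where $L=\lceil\log_2 2n\rceil$. By convexity and telescoping,
$$\rho_i(\bar\pi)\le3d\,(\pi_i^L/\pi_i^0)^{1/L}\le3d\,(2n)^{1/L}\le6d.$$
Return $\pi_i=\bar\pi_i+1/(3n)$. ∎

**Lemma 2.** In the same time one can compute vectors $\xi_1,\dots,\xi_D\in\mathbb R^d$, with $D=\widetilde O(d)$, and the matrix $K=\frac1D\sum_j\xi_j\xi_j^\top\succ0$. Define
$$\|g\|_*^2=g^\top Kg,\qquad \|x\|^2=x^\top K^{-1}x.$$
W.h.p. the following hold simultaneously for all $g,x\in\mathbb R^d$.

- **(a)** $\|a_i\|_*\le1$ and $(a_i^\top\xi_j)^2\le\Lambda=\widetilde O(1)$ for all $i,j$.
- **(b)** $\|AKg\|_2^2\le(n/d)\|g\|_*^2$.
- **(c)** $\|x\|^2\le24d\sum_i\pi_i(a_i^\top x)^2$.
- **(d)** At least $3/4$ of the indices $j$ satisfy $\|g\|_*/10\le|\xi_j^\top g|\le10\|g\|_*$.

*Proof.* By (T1), compute $H$ with $6d\,A^\top\Pi A\preceq H\preceq12d\,A^\top\Pi A$. Draw the $\xi_j$ independently from $\mathcal N(0,\frac34H^{-1})$, using a Cholesky factorization and fast matrix multiplication. By (T3), $\frac12H^{-1}\preceq K\preceq H^{-1}$.

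Lemma 1 gives $a_i^\top H^{-1}a_i\le1$. Together with Gaussian tail bounds, this proves (a). Part (b) follows from $A^\top A\preceq3nA^\top\Pi A\preceq(n/d)K^{-1}$. Part (c) follows from $K^{-1}\preceq2H$.

For (d), put $\sigma^2=\frac34g^\top H^{-1}g$. The set $\{\xi:\sigma/8\le|\xi^\top g|\le8\sigma\}$ has probability at least $0.88$. Such sets are Boolean combinations of four halfspaces, so they form a class of VC dimension $O(d)$. By (T3), each contains at least $3/4$ of the samples. Since $\frac23\sigma^2\le\|g\|_*^2\le\frac43\sigma^2$, part (d) follows. ∎

From now on we condition on the success of Lemmas 1 and 2. The matrix $AK$ is never formed.

## 3. Approximating $AKg$

**Lemma 3.** Fix $0<\alpha\le\beta/2$. After $\widetilde O(\operatorname{nnz}(C)+d^\omega)$ preprocessing, one can support a procedure $\mathrm{Est}(g)$ that returns:

- an implicit vector $\varphi$ with $\|\varphi-AKg\|_\infty\le\alpha$, any entry of which can be read in time $\widetilde O(d)$;
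- the list of nonzero entries of the vector $\psi$ given by $\psi_i=\varphi_i\mathbf 1[|\varphi_i|>\beta]$.

A call takes time
$$\widetilde O\big(d+d\|g\|_*^2/\alpha^2+n\|g\|_*^2/\beta^2\big).$$
These guarantees hold w.h.p. for any $\operatorname{poly}(n/\varepsilon)$ adaptively chosen calls.

*Proof.* **Step 1: the norm.** Let $\nu$ be ten times the median of $|\xi_j^\top g|$ over $\widetilde O(1)$ fresh uniform indices $j$. By (d), w.h.p. $\|g\|_*\le\nu\le100\|g\|_*$. (Fresh subsampling from a fixed pool is used similarly in [CN].)

**Step 2: the vector $\varphi$.** Let $w$ be the average of $\xi_j(\xi_j^\top g)$ over $m_0=1+\lfloor8\Lambda\nu^2/\alpha^2\rfloor$ fresh uniform indices. Then $\mathbb Ew=Kg$, and (a) gives
$$\operatorname{Var}(a_i^\top w)\le\Lambda\|g\|_*^2/m_0\le\alpha^2/8.$$
Store $\widetilde O(1)$ independent copies of $w$, at cost $\widetilde O(dm_0)$. Define $\varphi_i$ as the median of $a_i^\top w$ over the copies. The inequalities of Chebyshev and Chernoff give the stated accuracy w.h.p.

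**Step 3: the vector $\psi$.** Put $u=AKg$. If $\nu\le\beta/2$, then (a) gives $|\varphi_i|\le\nu+\alpha\le\beta$ for all $i$, and we return $\psi=0$.

Otherwise let $m$ be the least power of two with $m\ge64(n/d)\nu^2/\beta^2$. Then $n\le md=O(n\|g\|_*^2/\beta^2)$, so we may spend time $\widetilde O(md)$. If $m>n$, we read every entry of $\varphi$.

For the remaining case, the preprocessing draws $S_m$ for every power of two $m\le n$ and stores $S_mA$ as a sparse matrix. For $m\le d$ it also stores $S_mAK$, at cost $\widetilde O(d^\omega)$. We compute
$$S_mu=\begin{cases}(S_mAK)\,g,&m\le d,\\ (S_mA)(Kg),&m>d.\end{cases}$$
Both cases cost $\widetilde O(md)$, because $d^2\le md$ in the second.

By (T2) and (b), we obtain $\hat u$ with $\|\hat u-u\|_\infty\le\beta/8$. Call $i$ a candidate if $|\hat u_i|>3\beta/8$. If $|\varphi_i|>\beta$, then $|u_i|>\beta/2$, so $i$ is a candidate. Every candidate has $|u_i|>\beta/4$, so by (b) there are at most $m$ candidates. Reading $\varphi$ at the candidates determines $\psi$ exactly, in time $\widetilde O(md)$.

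**Adaptivity.** Steps 1 and 2 use fresh randomness, and Lemma 2 holds for all $g$. For Step 3 we argue as in [BLSS]. Define an *ideal run* as follows:

- whenever Step 1 or 2 fails, use $\nu=\|g\|_*$ and $\varphi=AKg$ instead;
- always obtain $\psi$ by thresholding $\varphi$ directly;
- charge each call the stated time.

The queries of the ideal run are independent of the matrices $S_m$. By a union bound, w.h.p. Steps 1 and 2 never fail and (T2) succeeds on all these queries. On that event, induction on the calls shows that the actual and ideal runs coincide. ∎

All expectations below refer to the ideal run, in which the guarantees always hold.

## 4. Gradient descent with small variation at every scale

Let $M=2^J$. A *dyadic interval* is a set of integers $[l2^j,(l+1)2^j)\subseteq[0,M)$. If $I$ is such an interval of length $2^j$, put
$$\gamma_I=\gamma_j=2-\frac{j+1}{J+1}\in[1,2].$$
For $0\le t<M$, let $\mathcal D(t)$ be the partition of $[0,t)$ into dyadic intervals of distinct lengths. It has at most $J$ members.

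Given $\eta>0$ and vectors $v,\bar g,g_0,\dots,g_{M-1}$, define
$$G_I=\eta\sum_{t\in I}g_t,\qquad z_t=v-K\Big(2\eta\bar g+\sum_{I\in\mathcal D(t)}\gamma_IG_I\Big),\qquad v'=v-KG_{[0,M)}. \tag{3}$$
The point $z_t$ does not depend on $g_t,g_{t+1},\dots$. Ordinary gradient descent corresponds to $\gamma_I=1$ and $\bar g=0$. Giving shorter intervals slightly more weight produces the extra term $V$ in the following bound.

**Lemma 4.** Let $V=\sum_I\|G_I\|_*^2$, summed over all dyadic intervals. For every $x^*$,
$$\eta\sum_tg_t^\top(z_t-x^*)+\frac V{2(J+1)}\le\frac12\|v-x^*\|^2-\frac12\|v'-x^*\|^2+\eta^2\sum_t\|g_t-\bar g\|_*^2.$$

*Proof.* Let $V_j$ be the contribution to $V$ of the intervals of length $2^j$. We have $I\in\mathcal D(t)$ exactly when $I$ is the left half of a dyadic interval whose right half $I'$ contains $t$. Also,
$$2G_I^\top KG_{I'}=\|G_{I\cup I'}\|_*^2-\|G_I\|_*^2-\|G_{I'}\|_*^2.$$
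Summing over these pairs, and then summing by parts,
$$\eta\sum_t\sum_{I\in\mathcal D(t)}\gamma_I\,g_t^\top KG_I=\frac12\sum_{j=0}^{J-1}\gamma_j(V_{j+1}-V_j)=\frac{V_J}2+\frac V{2(J+1)}-V_0.$$
Since $V_0=\eta^2\sum_t\|g_t\|_*^2$, this gives
$$\eta\sum_tg_t^\top(z_t-v)=-\frac{V_J}2-\frac V{2(J+1)}+\eta^2\sum_t\big(\|g_t\|_*^2-2g_t^\top K\bar g\big).$$
Each term in the last sum is at most $\|g_t-\bar g\|_*^2$. Expanding $\|v'-x^*\|^2$ gives
$$\eta\sum_tg_t^\top(v-x^*)=\frac12\|v-x^*\|^2-\frac12\|v'-x^*\|^2+\frac{V_J}2.$$
Add the last two identities. ∎

## 5. Proof of Theorem 1

Append the negative of every row of $[C\ b]$, and let $n$ denote the new number of rows. The objective becomes $F(x)=\max_i(Cx-b)_i$. Apply Lemmas 1 and 2 with all $p_i=\infty$, so that $A=C$.

We first obtain additive error $O(\varepsilon)$ under the assumption $F(0)=1$. A minimizer $x^*$ of $F$ then satisfies $\|Ax^*\|_\infty\le2$. By (c),
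$$\|x^*\|^2\le R^2:=96d.$$

### 5.1 Smoothing and variance reduction

Put $\mu=\varepsilon/(1+\ln n)$ and
$$f(x)=\mu\ln\sum_i\exp\big((Ax-b)_i/\mu\big).$$
Then $F\le f\le F+\varepsilon$. For $s\in\mathbb R^n$, let $\operatorname{sm}(s)$ be the probability vector proportional to $(e^{s_i/\mu})_i$. For a probability vector $y$, define the affine function
$$\ell_y(x)=y^\top(Ax-b)-\mu\sum_iy_i\ln y_i.$$
Direct substitution shows that
$$f(x)-\ell_y(x)=\mu\,\mathrm{KL}\big(y\,\|\operatorname{sm}(Ax-b)\big)\ge0. \tag{4}$$

The next estimator is a version of "sampling from the difference" [CJST] that uses a Metropolis ratio.

**Lemma 5.** Let $y=\operatorname{sm}(s)$ and $\bar y=\operatorname{sm}(r)$. Draw $i\sim y$ and $j\sim\bar y$ independently, and put
$$\kappa=\max\big\{0,\ 1-e^{(s_j-s_i+r_i-r_j)/\mu}\big\}.$$
Then
$$\mathbb E[\kappa(a_i-a_j)]=A^\top(y-\bar y),\qquad \mathbb E\|\kappa(a_i-a_j)\|_*^2\le16\,\mathrm{KL}(y\|\bar y).$$

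*Proof.* Let $P_{ij}=y_i\bar y_j$. Then $P_{ij}\kappa=P_{ij}-\min\{P_{ij},P_{ji}\}$. The minimum is symmetric in $(i,j)$ and $a_i-a_j$ is antisymmetric, so their product sums to zero. This proves the first claim.

If $P_{ij}\le P_{ji}$, then $\kappa=0$. Otherwise $\kappa=1-P_{ji}/P_{ij}\le2(1-\sqrt{P_{ji}/P_{ij}})$. With $Z=\sum_i\sqrt{y_i\bar y_i}$, we get
$$\mathbb E\kappa^2\le2\sum_{i,j}\big(\sqrt{P_{ij}}-\sqrt{P_{ji}}\big)^2=4(1-Z^2)\le-8\ln Z\le4\,\mathrm{KL}(y\|\bar y).$$
The last step is Jensen's inequality. Finally, $\|a_i-a_j\|_*\le2$ by (a). ∎

### 5.2 The algorithm

Fix $\theta\in(0,1/2]$, to be chosen later. Set
$$B=\big\lceil\theta^{-1}\ln(2/\varepsilon)\big\rceil,\qquad W_k=(1-\theta)^{B-k}R^2/\varepsilon\quad(0\le k\le B).$$
Let $M=2^J$ be the least power of two with $M\ge\max\{1,\,32\theta^2R^2/(\varepsilon\mu)\}$. Use Lemma 3 with
$$\alpha=\frac{\mu\sqrt\theta}{2(J+1)},\qquad\beta=\frac\mu{J+1}.$$

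Start from $x=v=0$. For $k=1,\dots,B$, run the following phase with $\eta=\theta W_k/M$. Within a phase, $z_t$ is given by (3), and
$$q_t=(1-\theta)x+\theta z_t.$$
The points $z_t$ and $q_t$ are not computed for $t>0$.

1. Compute exactly $r=Ax-b$, $\bar y=\operatorname{sm}(r)$, $\bar g=A^\top\bar y$, $q_0$ and $Aq_0-b$.
2. For $t=0,\dots,M-1$:
   - When an interval $I$ first appears in $\mathcal D(t)$, compute $(\varphi^I,\psi^I)=\mathrm{Est}(\theta\gamma_IG_I)$.
   - Define implicitly $s_t=Aq_0-b-\sum_{I\in\mathcal D(t)}\varphi^I$ and $y_t=\operatorname{sm}(s_t)$.
   - Draw $i\sim y_t$ and $j\sim\bar y$, and set $g_t=\bar g+\kappa(a_i-a_j)$ as in Lemma 5.
3. Replace $x$ by $x'=\frac1M\sum_tq_t$, and $v$ by $v'$.

### 5.3 Convergence

**Lemma 6.** Let $x_B$ be the output, and let $V_{\rm tot}$ be the sum of $V$ over all phases. Then
$$\mathbb E[F(x_B)-F(x^*)]\le4\varepsilon,\qquad\mathbb E V_{\rm tot}\le8(J+1)R^2.$$

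*Proof.* Consider step $t$ of phase $k$. We have $q_t=q_0-K\sum_{I\in\mathcal D(t)}\theta\gamma_IG_I$. Hence $\chi=(Aq_t-b-s_t)/\mu$ satisfies $\|\chi\|_\infty\le J\alpha/\mu\le\sqrt\theta/2$. By Hoeffding's lemma,
$$\mathrm{KL}\big(y_t\|\operatorname{sm}(Aq_t-b)\big)=\ln\mathbb E_{i\sim y_t}e^{\chi_i}-\mathbb E_{i\sim y_t}\chi_i\le\theta.$$
So (4) gives $f(q_t)\le\ell_{y_t}(q_t)+\mu\theta$. Since $\ell_{y_t}$ is affine,
$$\ell_{y_t}(q_t)=(1-\theta)\ell_{y_t}(x)+\theta\ell_{y_t}(x^*)+\theta(A^\top y_t)^\top(z_t-x^*).$$
Write $\delta(\cdot)=f(\cdot)-f(x^*)$. Applying (4) at $x$ and at $x^*$, and using $1-\theta\ge1/2$, we obtain
$$\delta(q_t)\le(1-\theta)\delta(x)-\frac\mu2\mathrm{KL}(y_t\|\bar y)+\theta(A^\top y_t)^\top(z_t-x^*)+\mu\theta. \tag{5}$$

Both $y_t$ and $z_t$ are fixed before $(i,j)$ is drawn. By Lemma 5, the conditional mean of $g_t$ is $A^\top y_t$, and the conditional mean of $\|g_t-\bar g\|_*^2$ is at most $16\,\mathrm{KL}(y_t\|\bar y)$.

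Multiply (5) by $\eta/\theta=W_k/M$, sum over $t$, take expectations, and apply Lemma 4. Each term $\mathrm{KL}(y_t\|\bar y)$ receives the coefficient $16\eta^2-\eta\mu/(2\theta)$. This coefficient is nonpositive, because
$$\eta\le\frac{\theta R^2}{\varepsilon M}\le\frac\mu{32\theta}.$$

Let $x_k,v_k$ be the values after phase $k$, and put $\Phi_k=W_k\delta(x_k)+\frac12\|v_k-x^*\|^2$. Convexity of $f$ and the identity $(1-\theta)W_k=W_{k-1}$ now give
$$\mathbb E\Phi_k+\frac{\mathbb EV}{2(J+1)}\le\mathbb E\Phi_{k-1}+\mu\theta W_k. \tag{6}$$

We sum (6) over $k$, using three bounds.

- Since $W_0\le R^2/2$ and $\delta(0)\le2$, we have $\Phi_0\le3R^2/2$.
- The error terms satisfy $\sum_k\mu\theta W_k\le\mu R^2/\varepsilon\le R^2$.
- Since $F\le f\le F+\varepsilon$, we have $\Phi_B\ge(R^2/\varepsilon)(F(x_B)-F(x^*))-R^2$.

The result is
$$\frac{R^2}\varepsilon\,\mathbb E[F(x_B)-F(x^*)]+\frac{\mathbb EV_{\rm tot}}{2(J+1)}\le4R^2.$$
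Both terms on the left are nonnegative, which proves the lemma. ∎

### 5.4 Running time

**Sampling.** Maintain explicitly
$$\tilde s_t=Aq_0-b-\sum_{I\in\mathcal D(t)}\psi^I,$$
together with a binary tree of partial sums of the numbers $\exp(\tilde s_{t,i}/\mu)$. Building the tree costs $O(n)$ per phase. Each $\psi^I$ enters once and leaves once, so the updates cost no more than the calls to $\mathrm{Est}$, up to a logarithmic factor.

We have $\|s_t-\tilde s_t\|_\infty\le J\beta\le\mu$. Propose $i\sim\operatorname{sm}(\tilde s_t)$ and accept it with probability
$$\exp\big((s_{t,i}-\tilde s_{t,i})/\mu-1\big)\in[e^{-2},1].$$
This yields an exact sample from $y_t$ after $O(1)$ expected trials, each costing $\widetilde O(d)$. A second tree samples from $\bar y$. Computing $\kappa$ needs only two entries of $s_t$.

**Other work.** Maintaining the vectors $G_I$ and the sum $\sum_t\sum_{I\in\mathcal D(t)}\gamma_IG_I$ costs $\widetilde O(d)$ per step. Steps 1 and 3 then need $O(1)$ products with $A$, $A^\top$ and $K$, at cost $O(N)$ per phase.

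**Total.** We have $B=\widetilde O(1/\theta)$ and $M=\widetilde O(1+\theta^2d/\varepsilon^2)$. The squared norms of the arguments of $\mathrm{Est}$ sum to at most $4\theta^2V_{\rm tot}$, and $\mathbb EV_{\rm tot}=\widetilde O(d)$ by Lemma 6. The expected time after preprocessing is therefore
$$\widetilde O\Big(B(N+Md)+\theta^2d\Big(\frac d{\alpha^2}+\frac n{\beta^2}\Big)\Big)=\widetilde O\Big(\frac N\theta+\frac{\theta d^2}{\varepsilon^2}+\frac{\theta^2nd}{\varepsilon^2}\Big).$$
Choose
$$\theta=\min\Big\{\frac12,\ \Big(\frac{N\varepsilon^2}{nd}\Big)^{1/3},\ \frac{\varepsilon\sqrt N}d\Big\}.$$
Since $N\le2nd$, the expected time is $\widetilde O\big(N^{2/3}(nd)^{1/3}\varepsilon^{-2/3}+d\sqrt N/\varepsilon\big)$.

### 5.5 Relative error and high probability

Abort a run if it exceeds five times the bound on its expected time. By Markov's inequality and Lemma 3, with probability at least $1-\frac15-\frac14-\frac1{100}>\frac12$ the actual run finishes with $F(x_B)\le F(x^*)+16\varepsilon$.

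Now drop the assumption $F(0)=1$, write $\mathrm{OPT}=\min F$, and assume $\varepsilon\le1/32$. Start from $x=x_{\rm ls}$. If $F(x)=0$, stop. Otherwise run the algorithm with right-hand side $(b-Cx)/F(x)$, and replace $x$ by $x+F(x)\,x_B$ if that lowers $F$. A successful run gives
$$F(x_{\rm new})\le\mathrm{OPT}+16\varepsilon F(x).$$
By (2), after $l$ successful runs,
$$F(x)\le\Big(\frac1{1-16\varepsilon}+2^{-l}\sqrt{2n}\Big)\mathrm{OPT}.$$
Thus $O(\log(n/\varepsilon))$ runs give $F(x)\le(1+33\varepsilon)\mathrm{OPT}$ w.h.p. Rescaling $\varepsilon$ proves Theorem 1. ∎

## 6. Proof of Theorem 2

**Lemma 7.** Let $p\in[2,\infty)$ and
$$\Psi(x)=\max\{\|C_1x-b_1\|_2,\ \|C_2x-b_2\|_p\},$$
where the stacked matrix has $n$ rows, none of them zero, and rank $d$. In time $\widetilde O(nd/\varepsilon^2+d^\omega)$ one can find, with probability at least $1/2$, a point $x$ with $\Psi(x)\le\min\Psi+\varepsilon\Psi(0)$.

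*Proof.* Scale so that $\Psi(0)=1$. Apply Lemmas 1 and 2 to the stacked matrix, with $p_i=2$ on the first block and $p_i=p$ on the second. Multiply the $i$th right-hand side by $\pi_i^{-1/p_i}$ to obtain $b'$. Then $\Psi(x)=h(Ax-b')$, where $h$ is the norm
$$h(u)=\max\Big\{\Big(\sum_{\text{block }1}\pi_iu_i^2\Big)^{1/2},\ \Big(\sum_{\text{block }2}\pi_i|u_i|^p\Big)^{1/p}\Big\}.$$
Since $\sum_i\pi_i\le1$, we have $h(u)\le\|u\|_\infty$, and Hölder's inequality gives $\sum_i\pi_iu_i^2\le2h(u)^2$. A minimizer $x^*$ satisfies $h(Ax^*)\le2$. So (c) gives $\|x^*\|^2\le R^2:=192d$.

Use (3) with $v=\bar g=0$ and $\eta=\varepsilon$. Let $M=2^J$ be the least power of two that is at least $R^2/\varepsilon^2$. Set $\beta=\varepsilon/(J+1)$ and $\alpha=\beta/2$. Obtain $\psi^I$ from $\mathrm{Est}(\gamma_IG_I)$, and maintain
$$\tilde s_t=-b'-\sum_{I\in\mathcal D(t)}\psi^I.$$
Then $\|\tilde s_t-(Az_t-b')\|_\infty\le J(\alpha+\beta)\le2\varepsilon$.

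At step $t$, compute a subgradient $y_t$ of $h$ at $\tilde s_t$ in time $O(n)$. It satisfies $y_t^\top\tilde s_t=h(\tilde s_t)$ and $y_t^\top u\le h(u)$ for all $u$. In particular $\|y_t\|_1\le1$. Therefore
$$\Psi(z_t)-\Psi(x^*)\le(A^\top y_t)^\top(z_t-x^*)+4\varepsilon.$$

Let $g_t=\operatorname{sign}(y_{t,i})\,a_i$ with probability $|y_{t,i}|$, and $g_t=0$ with the remaining probability. Its conditional mean is $A^\top y_t$, and $\|g_t\|_*\le1$. Lemma 4 gives
$$\varepsilon\sum_t\mathbb E[\Psi(z_t)-\Psi(x^*)]+\frac{\mathbb EV}{2(J+1)}\le\frac{R^2}2+5M\varepsilon^2\le6M\varepsilon^2.$$
Hence the average of the $z_t$ has expected error at most $6\varepsilon$, and $\mathbb EV=\widetilde O(d)$. The average is computed with one product by $K$.

The expected time after preprocessing is $\widetilde O(Mn+n\,\mathbb EV/\varepsilon^2)=\widetilde O(nd/\varepsilon^2)$. Apply Markov's inequality as in Section 5.5, and rescale $\varepsilon$. ∎

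We finish with the iterative refinement method of [AKPS]. It rests on the following inequality from that work. There is a constant $\Gamma=\Gamma(p)\ge1$ such that, for all real $r,u$,
$$\Gamma^{-1}\big(|r|^{p-2}u^2+|u|^p\big)\le|r+u|^p-|r|^p-p|r|^{p-2}ru\le\Gamma\big(|r|^{p-2}u^2+|u|^p\big).$$

Let $\mathcal L(x)=\|Cx-b\|_p^p$, with minimum $\mathcal L^*$ attained at $x^*$. At the current point $x$, put $r=Cx-b$, $g=-\nabla\mathcal L(x)$ and
$$Q(\Delta)=\sum_i|r_i|^{p-2}(c_i^\top\Delta)^2+\|C\Delta\|_p^p.$$
Summing the scalar inequality gives
$$Q(\Delta)/\Gamma\le\mathcal L(x+\Delta)-\mathcal L(x)+g^\top\Delta\le\Gamma Q(\Delta). \tag{7}$$
Note also that $Q(\tau\Delta)\le\tau^2Q(\Delta)$ for $0\le\tau\le1$.

Suppose $\mathcal L(x)>(1+\varepsilon)\mathcal L^*$. Then the gap $E=\mathcal L(x)-\mathcal L^*$ is at least $\varepsilon\mathcal L(x)/2$. So one of the guesses
$$\zeta=2^{-j}\mathcal L(x),\qquad0\le j\le\lceil\log_2(2/\varepsilon)\rceil,$$
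lies in $[E/2,E]$. Fix such a guess.

For $\Delta^*=x^*-x$, inequality (7) gives $g^\top\Delta^*\ge E+Q(\Delta^*)/\Gamma$. Hence $\lambda=\zeta/(g^\top\Delta^*)$ lies in $(0,1]$, and
$$g^\top(\lambda\Delta^*)=\zeta,\qquad Q(\lambda\Delta^*)\le\lambda Q(\Delta^*)\le\Gamma\zeta.$$

Define
$$\Psi(\Delta)=\max\bigg\{\Big(\frac1\zeta\sum_i|r_i|^{p-2}(c_i^\top\Delta)^2+16\Gamma^2\Big(\frac{g^\top\Delta}\zeta-1\Big)^2\Big)^{1/2},\ \frac{\|C\Delta\|_p}{\zeta^{1/p}}\bigg\}.$$
After omitting terms that vanish identically, this has the form required by Lemma 7, with at most $2n+1$ rows. It satisfies $\Psi(0)=4\Gamma$ and $\min\Psi\le\Psi(\lambda\Delta^*)\le\Gamma$.

Apply Lemma 7 with accuracy $1/4$. In time $\widetilde O(nd+d^\omega)$, and with probability at least $1/2$, it returns $\Delta$ with $\Psi(\Delta)\le2\Gamma$. Such a $\Delta$ satisfies
$$g^\top\Delta\ge\zeta/2,\qquad Q(\Delta)\le\Gamma'\zeta,\quad\text{where }\Gamma'=4\Gamma^2+(2\Gamma)^p.$$
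With $\tau=1/(4\Gamma\Gamma')$, inequality (7) yields
$$\mathcal L(x+\tau\Delta)\le\mathcal L(x)-\tau\zeta/2+\Gamma\Gamma'\tau^2\zeta\le\mathcal L(x)-\tau E/8.$$

A round tries all $O(\log(2/\varepsilon))$ guesses and keeps the best point, including $x$ itself. With probability at least $1/2$, it multiplies the gap by at most $1-\tau/8$, a constant depending only on $p$.

By (2), $\mathcal L(x_{\rm ls})\le(2n)^{p/2}\mathcal L^*$. Starting from $x_{\rm ls}$, we therefore reach $\mathcal L(x)\le(1+\varepsilon)\mathcal L^*$ w.h.p. within $O_p(\log(n/\varepsilon))$ rounds. This proves Theorem 2. ∎
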